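\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\def\RR{\mathbb R}
\def\Z{\mathbb Z}
\def\Ptnn{\mathcal P^J_{\geq0}}
\def\BB{\mathbf B}
\def\CC{\mathcal C}
\def\KK{\mathcal K}
\def\EE{\mathcal E}
\def\bi{\mathbf i}
\def\bt{\mathbf t}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\wt}{wt}

\title{The totally nonnegative part of $G/P$ is a string polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an explicit homeomorphism from the totally nonnegative part of a partial flag variety onto a convex polytope. It takes each closed cell onto a piecewise-linear ball which is a union of faces.
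\end{abstract}

\maketitle

\section{Introduction}

\noindent Fix a split real semisimple group $G$, assumed simply connected, and a subset $J$ of its set $I$ of simple roots. Write $\Ptnn$ for Lusztig's totally nonnegative part \cite{Lus94,Lus98} of the flag variety $\mathcal P^J=G/P_J$. The moment map identifies the nonnegative part of a projective toric variety with a polytope. We construct such a map for $\Ptnn$.

For simply-laced $G$, choose a dominant weight $\lambda$ with support $I\setminus J$ and a reduced word $\bi$ for the longest Weyl group element. Let $\BB_n$ be the dual canonical basis in degree $n$ of the corresponding homogeneous coordinate ring of $\mathcal P^J$, and let $\nu(b)$ be the string datum of $b\in\BB_n$. Let $F$ be a linear combination of all elements of $\BB_1$ with positive integer coefficients, and write $F^n=\sum_b[F^n]_b\,b$.

\begin{thm}\label{main}
There is a homeomorphism $\mu$ from $\Ptnn$ onto a convex polytope $\Delta$ with the following properties.
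\begin{enumerate}[(i)]
\item The closure of each cell is mapped onto a union of faces of $\Delta$. This union is a piecewise-linear ball, and the cell is mapped onto its interior.
\item If $G$ is simply laced, then $\Delta$ is the string polytope of $(\lambda,\bi)$, and $\mu$ is the uniform limit
\begin{equation}\label{eq:mu}
\mu(x)=\lim_{n\to\infty}\ \frac1n\sum_{b\in\BB_n}\frac{[F^n]_b\,b(x)}{F(x)^n}\,\nu(b).
\end{equation}
Otherwise, $\mu$ is the restriction of such a map for a simply-laced group, and $\Delta$ is a linear section of a string polytope.
\end{enumerate}
\end{thm}

The cells here are those of Lusztig and Rietsch \cite{Lus98,Rie99}. Galashin, Karp, and Lam proved that $\Ptnn$ is a closed ball \cite{GKL19}, and later that it is a regular CW complex \cite{GKL22}, as conjectured by Williams \cite{Wil}. Bao and He \cite{BH} extended the latter result to Kac--Moody groups; see \cite{EK,GW,HX,Lam} for recent analogues in other settings. The proofs of regularity in \cite{GKL22,BH} rely on the Poincar\'e conjecture, and give no formula for a homeomorphism. Theorem~\ref{main} contains the regularity theorem for $\Ptnn$. It realizes the whole complex inside the face complex of one polytope by an explicit map, and its proof uses neither the earlier regularity theorems nor the Poincar\'e conjecture. A version with symmetries also proves the regularity conjecture of Galashin and Pylyavskyy \cite{GP} for the planar Ising model (Corollary~\ref{cor:ising}). We do not treat Kac--Moody groups or amplituhedra, and we do not know whether $\mu$ is semialgebraic in general.

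Polytopes have appeared in this subject before. In \cite{PSW,RW}, cell closures are obtained as images of polytopes, under maps which need not be injective on the boundary. Morier-Genoud \cite{MG}, building on Caldero \cite{Cal}, attached unions of faces of string polytopes to Richardson varieties by toric degeneration; see also \cite{Fuj}. The closest work we know is that of Chang, Enugandla, and Hlavinka \cite{CEH}, who approach the analogy with toric varieties for Grassmannians through \emph{fence complexes} and degenerations of positroid varieties. We claim no priority for the Grassmannian case of the purely polyhedral Proposition~\ref{prop:cone} below.

The proof has two parts. First, multiplication by a suitable basis element contracts the union of faces attached to a cell to a point. This is a piecewise-linear counterpart of the flow in \cite{GKL19}, but it exists for every cell. Second, we read \eqref{eq:mu} as a law of large numbers for a random basis element, in the spirit of Vershik and Kerov \cite{VK}. Continuity of the limit comes from the standard Poisson structure, and injectivity from a concave function like the Chebyshev transform of Witt Nystr\"om \cite{WN}.

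\section{Preliminaries}

\noindent Varieties are complex and defined over $\RR$. The letter $C$ denotes a constant which may change from line to line, and never depends on $n$, $k$, $b$, or $x$.

\subsection{Cells}

Fix a pinning with maximal torus $T$, Borel subgroups $B^\pm$, and Chevalley generators $e_i,f_i$. Put $y_i(t):=\exp(tf_i)$. Let $\bi=(i_1,\dots,i_N)$ be a reduced word for the longest element $w_0$ of the Weyl group $W$, and set $y_\bi(\bt):=y_{i_1}(t_1)\cdots y_{i_N}(t_N)$. Then $\Ptnn$ is the closure of $\{y_\bi(\bt)P_J:\bt\in\RR_{>0}^N\}$.

In $G/B^+$, let $X_w$ and $X^v$ be the closures of the orbits $B^+wB^+/B^+$ and $B^-vB^+/B^+$. Let $R_{v,w}:=X_w\cap X^v$, and let $\mathring R_{v,w}$ be the intersection of the two orbits. Denote by $Q$ the set of pairs $g=(v,w)$ with $v\le w$ and $w$ minimal in $wW_J$. Let $\Pi_g$ and $\mathring\Pi_g$ be the images of $R_{v,w}$ and $\mathring R_{v,w}$ in $\mathcal P^J$. Put $\dim g:=\ell(w)-\ell(v)$, and order $Q$ by inclusion of the $\Pi_g$. We use the following facts.
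\begin{enumerate}[(C1)]
\item The projection $\mathring R_{v,w}\to\mathring\Pi_g$ is an isomorphism of smooth irreducible varieties of dimension $\dim g$. The $\mathring\Pi_g$ partition $\mathcal P^J$, and $\Pi_g=\bigsqcup_{h\le g}\mathring\Pi_h$. Every Richardson variety projects onto some $\Pi_g$. See \cite{KLS}.
\item The \emph{cell} $\Pi_g^{>0}:=\Ptnn\cap\mathring\Pi_g$ is a connected component of $\mathring\Pi_g(\RR)$, and is the image of the totally nonnegative part of $\mathring R_{v,w}$. Its closure is $\bigsqcup_{h\le g}\Pi_h^{>0}$. See \cite{Rie99,Rie06}.
\item With a minimum adjoined, $Q$ is graded, thin, and shellable \cite{Wil}. Hence the order complex of $Q_{<g}$ is a piecewise-linear sphere of dimension $\dim g-1$ \cite{DK}.
\item Let $\tau:=\sum_i(e_i+f_i)$. For $t>0$, the element $\exp(t\tau)$ maps $\Ptnn$ into the top cell \cite{Lus94,GKL19}.
\end{enumerate}

\subsection{Semilinear sets}

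A subset of $\RR^d$ is \emph{semilinear} if it is a Boolean combination of rational affine half-spaces. A map is \emph{PL} if it is continuous and has semilinear graph. Semilinear sets are stable under projection, and their rational points are dense in them. So a statement about semilinear sets and PL maps can be checked at rational points. If it is invariant under positive scaling, it can be checked at lattice points. We refer to this as \emph{density}.

\subsection{Canonical basis}

From here until Section~\ref{sec:fold}, $G$ is simply laced. Let $V_\kappa$ be the irreducible module with highest weight $\kappa$ and highest weight vector $v_\kappa$. The ring $\bigoplus_\kappa V_\kappa^*$ of sections of line bundles on $G/B^+$ has the dual canonical basis $\BB$. We write $[\phi]_b$ for the coefficient of $b\in\BB$ in $\phi$, and $\phi\ge0$ if all these coefficients are nonnegative. A derivation $D$ is \emph{positive} if $Db\ge0$ for all basis elements $b$. For $b\in V_\kappa^*$, put $b(\bt):=b(y_\bi(\bt)v_\kappa)$. Let $\xi_{w\kappa}\in\BB$ be dual to the extremal vector of weight $w\kappa$, and let $\rho$ be the sum of the fundamental weights.
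\begin{enumerate}[(B1)]
\item The structure constants of $\BB$ are nonnegative integers, and $e_i,f_i$ act by positive derivations \cite[14.4.13, 22.1.7]{Lus93}. In particular, the polynomial $b(\bt)$ has nonnegative coefficients.
\item The lexicographically largest term of $b(\bt)$ is $\bt^{\nu(b)}$, with coefficient $1$. The \emph{labels} $(\kappa,\nu(b))$ identify $\BB$ with the lattice points of a rational polyhedral cone $\CC$ \cite{Lit,BZ,Kav}. We write $b_z$ for the element with label $z$. Comparing leading terms shows that
\begin{equation}\label{eq:add}
[b_zb_{z'}]_{b_{z+z'}}=1.
\end{equation}
\item Changing $\bi$ changes the labels by a homogeneous PL homeomorphism of cones, which is bijective on lattice points \cite{BZ}. The Sch\"utzenberger involution $\eta$ is a ring automorphism which permutes $\BB$, and it also acts on labels by such a homeomorphism \cite[\S2]{MG}. It exchanges $X_w$ with $X^{w_0w}$, and $\xi_{w\kappa}$ with $\xi_{w_0w\kappa}$.
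\item The set $\BB_w$ of basis elements which do not vanish identically on $X_w$ is linearly independent on $X_w$ \cite{Kas93}. If $\bi$ begins with a reduced word for $w$, then $\BB_w$ consists of the $b$ with $\nu_j(b)=0$ for all $j>\ell(w)$ \cite{Lit}.
\item For $b\in\BB_w$, the product $\xi_{w\kappa}b$ agrees on $X_w$ with an element of $\BB_w$ \cite[\S6]{Kim}; see also \cite[\S8.2]{Kas94}.
\item If $\kappa$ is regular, then an element of $V_\kappa^*$ which vanishes on $R_{v,w}$ is the sum of one vanishing on $X_w$ and one vanishing on $X^v$. This follows from the compatible Frobenius splitting of $X_w$ and $X^v$ \cite[\S\S1.2, 1.6, 2.3]{BK}.
\end{enumerate}

The homogeneous coordinate ring of $\mathcal P^J$ is $A:=\bigoplus_nV_{n\lambda}^*$. It is generated in degree one, and has basis $\bigsqcup_n\BB_n$. We label $b\in\BB_n$ by $(n,\nu(b))$. These labels are the lattice points of $\KK:=\{(n,\nu):n\ge0,\ (n\lambda,\nu)\in\CC\}$. The \emph{string polytope} $\Delta$ is the slice $n=1$ of $\KK$.

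We represent each $x\in\Ptnn$ by the vector in $V_\lambda$ with $F(x)=1$. By (B1), $b(x)\ge0$ for all $b\in\BB_n$. Moreover,
\begin{equation}\label{eq:bounds}
1\le[F^n]_b\le C^n,\qquad 0\le b(x)\le1.
\end{equation}
Indeed, $b$ occurs in some product of elements of $\BB_1$, which gives the first inequality. Evaluating $F^n$ at $\bt=(1,\dots,1)$ gives the second, and evaluating it at $x$ then gives $b(x)\le1$.

\begin{example}\label{ex:flag}
For $G=\SL_3$ and $J=\emptyset$, the ring $\bigoplus_\kappa V_\kappa^*$ is generated by the coordinates $u_1,u_2,u_3$ of a line and $z_1,z_2,z_3$ of a plane containing it, subject to $u_2z_2=u_1z_1+u_3z_3$. The basis $\BB$ consists of the monomials not divisible by $u_2z_2$. For $\bi=(1,2,1)$ we have $u(\bt)=(1,t_1+t_3,t_2t_3)$ and $z(\bt)=(t_1t_2,t_2,1)$. For $\lambda=\rho$, the polytope $\Delta$ is given by
\[
0\le\nu_3\le1,\qquad \nu_3\le\nu_2\le1+\nu_3,\qquad 0\le\nu_1\le1+\nu_2-2\nu_3.
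\]
It has six facets, whereas $\Ptnn$ has four two-dimensional cells.
\end{example}

\subsection{Poisson structure}

The ring $A$ is the specialization at $q=1$ of the quantum homogeneous coordinate ring. So it has a Poisson bracket $\{a,b\}:=\frac{ab-ba}{q-1}\big|_{q=1}$, which induces the standard Poisson structure on $\mathcal P^J$ up to a scalar. By \cite[Theorem~1.5]{GY}, the $\mathring\Pi_g$ are the $T$-orbits of symplectic leaves. Thus the tangent spaces of $\Pi_g^{>0}$ are spanned by the vector fields of $T$ and the Hamiltonian vector fields of the functions $a/F$, for $a\in\BB_1$.

Let $\EE$ be the derivation of $A$ which multiplies elements of degree $n$ by $n$.

\begin{lem}\label{lem:poisson}
For $a\in\BB_1$ and $C$ large enough, both derivations $Ca\,\EE\pm\{a,\cdot\}$ are positive.
\end{lem}

\begin{proof}
Let $b\in\BB_n$. Let $c(q)$ and $c'(q)$ be the coefficients of a basis element in the quantum products $ab$ and $ba$. They lie in $\Z_{\ge0}[q^{\pm1}]$ by \cite[14.4.13]{Lus93}, and $c(1)=c'(1)$. It suffices to show that their exponents are $O(n)$, since then the derivative of $c-c'$ at $1$ has absolute value at most $Cn\,c(1)$.

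Up to a factor $q^{O(n)}$, these coefficients are structure constants of the coproduct on the canonical basis. By \cite[\S9.2, Chapter~13]{Lus93}, their exponents are the perverse degrees occurring in $\varpi_!\iota^*L[d]$, where $L$ is a simple perverse sheaf, $\iota$ is a linear inclusion, and $\varpi$ is a linear projection. The codimension of $\iota$, the fiber dimension of $\varpi$, and the shift $d$ are bilinear in the two dimension vectors involved. One of these vectors is bounded and the other is $O(n)$, so all three numbers are $O(n)$. The functors $\iota^*$ and $\varpi_!$ move perverse degrees by at most the codimension and the fiber dimension, respectively.
\end{proof}

\section{Proof of Theorem~\ref{main}}

\noindent In Section~\ref{sec:poly} we construct the balls $\Delta_g\subset\Delta$ which will be the images of the closed cells. We study the map $\mu$ in Sections~\ref{sec:lln}--\ref{sec:inj}, and finish the simply-laced case in Section~\ref{sec:sl}. The other types follow by folding, in Section~\ref{sec:fold}.

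\subsection{Unions of faces}\label{sec:poly}

Fix $g=(v,w)\in Q$, and put $R:=R_{v,w}$. Let $\BB_g\subset\BB$ be the set of elements which do not vanish identically on $R$.

\begin{lem}\label{lem:delta}
\begin{enumerate}[(a)]
\item The set $\BB_g$ is linearly independent on $R$. Its labels are the lattice points of a union $\CC_g$ of faces of $\CC$. We write $\KK_g\subset\KK$ and $\Delta_g\subset\Delta$ for the corresponding unions of faces.
\item There exist $M\ge1$, an element $\delta\in\BB_g\cap\BB_M$ whose zero locus in $\Pi_g$ is $\bigcup_{h<g}\Pi_h$, and a homogeneous PL map $\Phi:\RR_{\ge0}\times\KK_g\to\KK_g$, such that
\begin{equation}\label{eq:Phi}
\delta^jb_z=b_{\Phi(j,z)}\quad\text{on $\Pi_g$, for all lattice points $(j,z)$.}
\end{equation}
If $j$ is an integer and $\Phi(j,z)$ is a lattice point, then $z$ is a lattice point.
\end{enumerate}
\end{lem}

\begin{proof}
In the coordinates of (B4), the labels of $\BB_w$ are the lattice points of a face $\CC_w$. By (B5) and \eqref{eq:add}, multiplication by $\xi_{w\kappa}$ on $X_w$ translates labels by the label of $\xi_{w\kappa}$. This vector is additive in $\kappa$, so the translation $L^\kappa:\CC_w\to\CC_w$ makes sense for all real dominant $\kappa$. We transport $\CC_w$ and $L^\kappa$ to our fixed coordinates using (B3). Conjugating the same construction for $w_0v$ by $\eta$, we get a closed semilinear cone $\CC^v$ and maps $\bar L^\kappa:\CC^v\to\CC^v$, which describe multiplication by $\xi_{v\kappa}$ on $X^v$.

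(a) By (B4) and (B6), in regular weights the sections vanishing on $R$ are spanned by the basis elements with labels outside $\CC_w\cap\CC^v$. A section $\phi$ of arbitrary weight vanishes on the irreducible variety $R$ if and only if $\xi_{w\rho}^k\phi$ does, for any one $k\ge1$. This product has regular weight. Hence $\BB_g$ is linearly independent on $R$, and $b_z\in\BB_g$ if and only if $z\in\CC_w$ and $L^{k\rho}z\in\CC^v$. Define the closed semilinear set
\[
\CC_g:=\{z\in\CC_w:L^\rho z\in\CC^v\}.
\]
Since $L^{k\rho}(kz)=kL^\rho z$, a rational point $z$ lies in $\CC_g$ if and only if any one, equivalently each, of its positive multiples in the lattice is a label of $\BB_g$. So $\CC_g$ is a cone, by density.

Let $z\in\CC_g$ be a lattice point, and let $z'$ be a lattice point of the smallest face of $\CC$ containing $z$. For large $k$ we have $kz=z'+z''$ with $z''\in\CC$. By \eqref{eq:add}, the element $b_{kz}\in\BB_g$ occurs in $b_{z'}b_{z''}$. This product is therefore nonzero on $R$, so $z'\in\CC_g$. By density, $\CC_g$ is a union of faces.

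(b) As $w$ is minimal in $wW_J$, the locus $\xi_{w\lambda}\ne0$ in $X_w$ is the open Schubert cell. This cell projects isomorphically onto the affine locus $\xi_{w\lambda}\neq0$ in the image of $X_w$ in $\mathcal P^J$. The function $\xi_{v\rho}/\xi_{w\rho}$ is regular on it, so it equals $\phi/\xi_{w\lambda}^{M-1}$ for some $M$ and some $\phi\in A$ of degree $M-1$. Put $\delta:=\phi\,\xi_{w\lambda}$. Then
\begin{equation}\label{eq:delta}
\delta\,\xi_{w\rho}=\xi_{w\lambda}^M\,\xi_{v\rho}\quad\text{on }R.
\end{equation}
The locus $\delta\ne0$ in $R$ is where both $\xi_{w\lambda}$ and $\xi_{v\rho}$ are nonzero, which is $\mathring R_{v,w}$. By (C1), $\delta$ has the stated zero locus in $\Pi_g$.

Let $(j,z)$ be a lattice point. By \eqref{eq:delta}, the product $(\delta^jb_z)\,\xi_{w\rho}^j$ agrees on $R$ with the element of $\BB_g$ labeled by $L^{jM\lambda}\bar L^{j\rho}z$. Multiplication by $\xi_{w\rho}^j$ on $R$ maps $\BB_g$ injectively into itself. Hence $\delta^jb_z$ agrees on $R$ with a single element of $\BB_g$, whose label is $\Phi(j,z)$, where
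\[
\Phi(t,z):=(L^{t\rho})^{-1}L^{tM\lambda}\bar L^{t\rho}z.
\]
Taking $(j,z)=(1,0)$ shows that we may assume $\delta\in\BB_g$. By density, $\Phi$ is defined on all of $\RR_{\ge0}\times\KK_g$ and takes values in $\KK_g$. The last assertion holds because, for integral $t$, each factor of $\Phi$ is an integral translation in suitable coordinates from (B3).
\end{proof}

We abbreviate $\Phi^t:=\Phi(t,\cdot)$. This map raises the degree by $tM$. By \eqref{eq:Phi} and density, it is injective and $\Phi^s\Phi^t=\Phi^{s+t}$. If $h\le g$, then $\KK_h\subset\KK_g$. Put
\[
\partial\KK_g:=\{0\}\cup\bigcup_{h<g}\KK_h,\qquad \partial\Delta_g:=\bigcup_{h<g}\Delta_h,\qquad \Delta_g^\circ:=\Delta_g\setminus\partial\Delta_g.
\]

\begin{prop}\label{prop:cone}
The map $\Phi$ restricts to a bijection $\RR_{\ge0}\times\partial\KK_g\to\KK_g$. The sets $\Delta_g^\circ$ partition $\Delta$, and $\Delta_g$ is a piecewise-linear ball of dimension $\dim g$ with interior $\Delta_g^\circ$.
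\end{prop}

\begin{proof}
By Lemma~\ref{lem:delta}(a), the ideal $I_g\subset A$ of $\Pi_g$ is spanned by basis elements. By \eqref{eq:Phi}, so is $I_g+(\delta)$. We claim that
\begin{equation}\label{eq:interior}
\KK_g\setminus\partial\KK_g=\bigcup_{s>0}\Phi^s(\KK_g).
\end{equation}
By density, it is enough to consider lattice points. For $j\ge1$, the element $\delta^jb$ vanishes on every $\Pi_h$ with $h<g$, which gives the inclusion $\supset$. Conversely, let $z$ be a lattice point of the left side. Then $b_z$ vanishes on the zero locus of $\delta$ in $\Pi_g$, so $b_z^k\in I_g+(\delta)$ for some $k$. The element $b_{kz}$ occurs in $b_z^k$ and does not lie in $I_g$. Hence $kz\in\Phi^1(\KK_g)$, and $z\in\Phi^{1/k}(\KK_g)$.

Given $z\in\KK_g$, compactness provides a largest $t$ for which $z=\Phi^tz'$ with $z'\in\KK_g$. By \eqref{eq:interior}, we have $z'\in\partial\KK_g$ for this $t$ and for no smaller one. This proves the first assertion. Restricting to degree one, we obtain a PL homeomorphism from the cone over $\partial\Delta_g$ onto $\Delta_g$ which is the identity on $\partial\Delta_g$.

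Next, let $z\neq0$ be a lattice point of $\KK_g\cap\KK_{g'}$. For every $k$, the element $b_{kz}$ lies in neither $I_g$ nor $I_{g'}$. Both ideals are spanned by basis elements, so $b_z^k\notin I_g+I_{g'}$. Thus $b_z$ does not vanish identically on $\Pi_g\cap\Pi_{g'}$. By (C1) and density,
\[
\Delta_g\cap\Delta_{g'}=\bigcup_{h\le g,\ h\le g'}\Delta_h.
\]
Therefore the $\Delta_g^\circ$ partition $\Delta$. Coning one element of $Q$ at a time now gives a PL homeomorphism from the order complex of $Q$ to $\Delta$, which takes the order complex of $Q_{\le g}$ onto $\Delta_g$. By (C3), $\partial\Delta_g$ is a PL sphere of dimension $\dim g-1$, and the cone over it is a PL ball.
\end{proof}

For $z\in\KK_g$, let $t_g(z)$ be the number $t$ found in this proof. The function $t_g$ is continuous and homogeneous, and it is positive exactly off $\partial\KK_g$. For a lattice point $z$ and an integer $j\ge0$, Lemma~\ref{lem:delta}(b) shows that
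\begin{equation}\label{eq:div}
t_g(z)\ge j\quad\Longleftrightarrow\quad b_z\text{ agrees on $\Pi_g$ with an element of }\delta^j\BB_g.
\end{equation}

\subsection{A law of large numbers}\label{sec:lln}

For $x\in\Ptnn$, let $\beta_n$ be the random element of $\BB_n$ which equals $b$ with probability $[F^n]_b\,b(x)$. The expression under the limit in \eqref{eq:mu} is the expectation of $\nu(\beta_n)/n$.

\begin{lem}\label{lem:sub}
There is a nonempty open set of $p\in\RR_{>0}^N$ for which the function $f(b):=\langle p,\nu(b)\rangle$ on the basis of $A$ has the following properties.
\begin{enumerate}[(a)]
\item If $b$ occurs in $b'b''$, then $f(b)\le f(b')+f(b'')$.
\item If $D$ is a positive derivation of $A$ and $b'$ occurs in $Db$, then $f(b')\le f(b)+C$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a finite set $Z$ of basis elements whose labels generate the semigroup of lattice points of $\KK$. Give the variable $t_j$ weight $p_j$. We require that $\bt^{\nu(\zeta)}$ be the unique monomial of largest weight in $\zeta(\bt)$, for each $\zeta\in Z$. This is an open condition, and it holds when $p_1\gg\dots\gg p_N>0$.

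Write the label of $b$ as the sum of the labels of $\zeta_1,\dots,\zeta_r\in Z$. By \eqref{eq:add} and (B1), we have $b\le\zeta_1\cdots\zeta_r$, so every monomial of $b(\bt)$ occurs in this product. Hence $f(b)$ is the weighted degree of $b(\bt)$. There is no cancellation by (B1), so (a) follows. For (b), apply (a) to the inequality $Db\le\sum_j(D\zeta_j)\prod_{l\ne j}\zeta_l$, and use that $Z$ is finite.
\end{proof}

Fix such a $p$. We have $0\le f\le Cn$ on $\BB_n$. Let $m_n(x)$ be the expectation of $f(\beta_n)$.

\begin{lem}\label{lem:lln}
For each $x\in\Ptnn$, the limit \eqref{eq:mu} exists, and $\nu(\beta_n)/n\to\mu(x)$ in probability. We have $\langle p,\mu(x)\rangle=\inf_nm_n(x)/n$. If $x\in\Pi_g^{>0}$, then $\mu(x)\in\Delta_g^\circ$ and
\begin{equation}\label{eq:proper}
\delta(x)\ge C^{-1/t_g(\mu(x))}.
\end{equation}
\end{lem}

\begin{proof}
To sample $\beta_{n+n'}$, we may draw independent copies $\beta,\beta'$ of $\beta_n,\beta_{n'}$, and then pick $b$ with probability $[\beta\beta']_b\,b(x)/(\beta(x)\beta'(x))$. By Lemma~\ref{lem:sub}(a), this gives $m_{n+n'}\le m_n+m_{n'}$. So $m_n/n$ converges to its infimum $m$. Iterating the construction, we can bound $f(\beta_n)$ by $Ck$ plus a sum of $\lfloor n/k\rfloor$ independent copies of $f(\beta_k)$. By the usual law of large numbers, with $k$ large, the probability that $f(\beta_n)/n>m+\epsilon$ tends to $0$ for each $\epsilon>0$. Since $f(\beta_n)/n$ is bounded and has mean at least $m$, it tends to $m$ in probability. The admissible $p$ span $\RR^N$, so the first two assertions follow.

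Let $x\in\Pi_g^{>0}$. Then $\beta_n\in\BB_g$ almost surely, so $\mu(x)\in\Delta_g$. By \eqref{eq:bounds} we can write $F^M=\delta+H$ with $H\ge0$. In the expansion $F^{Mk}=\sum_j\binom kj\delta^jH^{k-j}$, the terms with $j\ge k\delta(x)/2$ carry probability tending to $1$ as $k\to\infty$. By \eqref{eq:div}, we get $t_g(\mu(x))\ge\delta(x)/(2M)>0$. Thus $\mu(x)\in\Delta_g^\circ$.

Finally, let $0<s<t_g(\mu(x))$. The probability that $t_g(n,\nu(\beta_n))\ge sn$ tends to $1$. By \eqref{eq:div} and \eqref{eq:bounds}, it is at most $|\BB_n|\,C^n\delta(x)^{\lfloor sn\rfloor}$. As $|\BB_n|$ grows polynomially, we have $C\delta(x)^s\ge1$. This gives \eqref{eq:proper}.
\end{proof}

\subsection{Continuity}

For $x\in\Ptnn$, write $x_t$ for the point $\exp(t\tau)x$.

\begin{lem}\label{lem:cont}
The restriction of $\mu$ to each cell is continuous. For every $x\in\Ptnn$, we have $\mu(x_t)\to\mu(x)$ as $t\to0^+$.
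\end{lem}

\begin{proof}
For $\phi\in A$, put $\widehat\phi:=\sum_b[\phi]_bf(b)\,b$. Then $m_n=\widehat{F^n}/F^n$ is a rational function on $\mathcal P^J$ which is smooth near $\Ptnn$. The averages $\bar m_k:=\frac1k\sum_{n=1}^km_n/n$ converge pointwise to $m=\langle p,\mu\rangle$. Let $D$ be a positive derivation of $A$ of degree $j\in\{0,1\}$. We claim that
\begin{equation}\label{eq:deriv}
D\bar m_k\ge-C\quad\text{on $\Ptnn$, for all $k$.}
\end{equation}

By Lemma~\ref{lem:sub}, for $\phi,\psi\ge0$ we have
\[
\widehat{\phi\psi}\le\widehat\phi\,\psi+\phi\,\widehat\psi,\qquad \widehat{D\phi}\le D\widehat\phi+C\,D\phi.
\]
Put $H:=DF\ge0$, and choose $c$ so that $H':=cF^{j+1}-H\ge0$. Evaluate at a point of $\Ptnn$, where $F=1$ and $0\le H\le c$. The second inequality, with $\phi=F^n$, gives
\[
\tfrac1nDm_n=\tfrac1nD\widehat{F^n}-m_nH\ge\widehat{F^{n-1}H}-m_nH-C.
\]
The first inequality gives
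\[
\widehat{F^{n-1}H}=c\,m_{n+j}-\widehat{F^{n-1}H'}\ge c\,m_{n+j}-(c-H)\,m_{n-1}-C.
\]
Since $m_n-m_{n-1}\le m_1\le C$, we conclude that
\[
\tfrac1nDm_n\ge c\,(m_{n+j}-m_{n-1})-C.
\]
The sum of $m_{n+j}-m_{n-1}$ over $1\le n\le k$ telescopes, and is at least $-m_1$. This proves \eqref{eq:deriv}.

The derivation $\EE$ annihilates $\bar m_k$. So Lemma~\ref{lem:poisson} and \eqref{eq:deriv} give $|\{a,\bar m_k\}|\le C$ for $a\in\BB_1$. It follows that $\{a/F,\bar m_k\}=\{a,\bar m_k\}-a\{F,\bar m_k\}$ is bounded on $\Ptnn$ uniformly in $k$. An element $h$ of the Lie algebra of $T$ acts diagonally on $\BB_n$ with eigenvalues $O(n)$. Hence $C\EE\pm h$ is positive, and $|h\bar m_k|\le C$ as well. These vector fields span the tangent spaces of each cell. The functions $\bar m_k$ are therefore locally Lipschitz on the cell, uniformly in $k$, and so their limit $m$ is continuous on it.

The derivation $\tau$ is positive by (B1). Integrating \eqref{eq:deriv} along $x_t$ gives $m(x_t)\ge m(x)-Ct$. On the other hand, $m=\inf_nm_n/n$ is upper semicontinuous on $\Ptnn$. Hence $m(x_t)\to m(x)$. Both conclusions hold for a spanning set of $p$, so they hold for $\mu$.
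\end{proof}

\subsection{Injectivity}\label{sec:inj}

A point $x\in\Ptnn$ is determined by the probability vector with entries $x_a:=[F]_a\,a(x)$, for $a\in\BB_1$.

\begin{lem}\label{lem:inj}
For each $\theta\in\RR^{\BB_1}$ there is a continuous function $\Psi_\theta$ on $\Delta$ such that
\begin{equation}\label{eq:star}
\sum_ax_a\theta_a\ \le\ \Psi_\theta(\mu(x))\ \le\ \log\sum_ax_ae^{\theta_a}\qquad\text{for all }x\in\Ptnn.
\end{equation}
\end{lem}

\begin{proof}
Put $F_\theta:=\sum_a[F]_ae^{\theta_a}a$. For a lattice point $z=(n,\nu)$ of $\KK$, put $s_\theta(z):=\log[F_\theta^n]_{b_z}$. By \eqref{eq:bounds} and \eqref{eq:add}, we have $|s_\theta(z)|\le Cn$ and $s_\theta(z+z')\ge s_\theta(z)+s_\theta(z')$. For a rational point $y\in\Delta$, let $S_\theta(y)$ be the supremum of $s_\theta(k,ky)/k$ over those $k$ with $ky$ integral. By superadditivity, this supremum is also the limit, and $S_\theta$ is bounded and concave. It therefore extends continuously from the rational points of the relative interior of $\Delta$ to the whole relative interior. Since $\Delta$ is a polytope, the latter function extends continuously to $\Delta$ \cite[Theorem~10.3]{Roc}. We write $S_\theta$ for this extension, and set $\Psi_\theta:=S_\theta-S_0$.

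As in \cite{WN}, we have
\begin{equation}\label{eq:cheb}
s_\theta(n,\nu)/n\to S_\theta(y)\quad\text{if $n\to\infty$ and $\nu/n\to y$, with $y$ in the relative interior.}
\end{equation}
Indeed, for large $n$ we have $s_\theta(n,\nu)/n\le S_\theta(\nu/n)$ by definition. For the lower bound, take a small $\epsilon>0$ and a rational $y'\in\Delta$ within $\epsilon^2$ of $y$. Choose $k$ with $s_\theta(k,ky')/k\ge S_\theta(y')-\epsilon$, and put $r:=\lfloor(1-\epsilon)n/k\rfloor$. For large $n$, the lattice point $(n,\nu)-r(k,ky')$ has degree about $\epsilon n$, and its rescaling to degree one is within $O(\epsilon)$ of $y$. So it lies in $\KK$. Superadditivity gives $s_\theta(n,\nu)\ge r\,s_\theta(k,ky')-C\epsilon n$, and \eqref{eq:cheb} follows.

Now let $x$ be in the top cell. Choose $(a_1,\dots,a_n,b)\in\BB_1^n\times\BB_n$ at random, with probability
\[
[F]_{a_1}\cdots[F]_{a_n}\,[a_1\cdots a_n]_b\,b(x).
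\]
Then $b$ is distributed as $\beta_n$, and the $a_j$ are independent with law $(x_a)$. The conditional expectation of $\exp(\theta_{a_1}+\dots+\theta_{a_n})$ given $b$ is $[F_\theta^n]_b/[F^n]_b$. Applying Jensen's inequality once conditionally on $b$ and once unconditionally, we get
\[
n\sum_ax_a\theta_a\ \le\ \mathbb E\log\frac{[F_\theta^n]_{\beta_n}}{[F^n]_{\beta_n}}\ \le\ n\log\sum_ax_ae^{\theta_a}.
\]
By Lemma~\ref{lem:lln} and Proposition~\ref{prop:cone}, $\mu(x)$ is in the relative interior of $\Delta$. So by \eqref{eq:cheb} and bounded convergence, the middle term divided by $n$ tends to $\Psi_\theta(\mu(x))$. This proves \eqref{eq:star} on the top cell. For arbitrary $x$, apply it to $x_t$, which lies in the top cell by (C4), and let $t\to0^+$ using Lemma~\ref{lem:cont}.
\end{proof}

\subsection{Simply-laced case}\label{sec:sl}

Suppose that points $x^{(j)}$ of $\Ptnn$ converge to $x'$, and that $\mu(x^{(j)})\to\mu(x)$. By \eqref{eq:star},
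\[
\sum_ax'_a\theta_a\le\Psi_\theta(\mu(x))\le\log\sum_ax_ae^{\theta_a}\qquad\text{for all }\theta.
\]
The outer terms agree at $\theta=0$, so their gradients agree there, and $x'=x$. Taking a constant sequence shows that $\mu$ is injective. Since $\Ptnn$ is compact, the same statement shows that $\mu^{-1}$ is continuous on the image of $\mu$.

We show that $\mu(\Pi_g^{>0})=\Delta_g^\circ$. By Lemmas~\ref{lem:lln} and~\ref{lem:cont}, $\mu$ is a continuous injection $\Pi_g^{>0}\to\Delta_g^\circ$. Both spaces are manifolds of dimension $\dim g$, so the image is open by invariance of domain. Suppose that $x^{(j)}\in\Pi_g^{>0}$ and $\mu(x^{(j)})\to y\in\Delta_g^\circ$. By \eqref{eq:proper}, the numbers $\delta(x^{(j)})$ are bounded away from $0$. So a subsequence converges to a point $x\in\Ptnn\cap\Pi_g$ with $\delta(x)\neq0$. Then $x\in\Pi_g^{>0}$, and $y=\mu(x)$ by Lemma~\ref{lem:cont}. The image is thus also closed in the connected space $\Delta_g^\circ$, and equals it.

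It follows that $\mu:\Ptnn\to\Delta$ is a bijection with continuous inverse. As $\Delta$ is compact, $\mu$ is a homeomorphism. Property (i) holds by Lemma~\ref{lem:delta}(a) and Proposition~\ref{prop:cone}.

It remains to check that the convergence in \eqref{eq:mu} is uniform. Since $m$ is continuous, $\Ptnn$ is covered by finitely many open sets, on each of which $m_k/k<m+\epsilon$ for some $k$. On such a set, subadditivity gives $m\le m_n/n\le m+\epsilon+Ck/n$. This completes the proof of Theorem~\ref{main} for simply-laced $G$.

\begin{example}
In the setting of Example~\ref{ex:flag}, take $F=(u_1+u_2+u_3)(z_1+z_2+z_3)$, and scale both factors to equal $1$. A typical monomial of $F^n$ has exponents close to $nu_j$ and $nz_j$. It contains about $n\min(u_2,z_2)$ factors $u_2z_2$, each of which is rewritten as $u_3z_3$ with probability $u_3z_3/(u_2z_2)$. This gives
\[
\mu=(1-u_1+z_1-s,\ 1+u_3-z_3,\ s),\qquad s:=u_3+\frac{u_3z_3}{\max(u_2,z_2)},
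\]
where the fraction is read as $0$ if its denominator vanishes. The closed cells $u_3=0$ and $z_3=0$ map onto one facet of $\Delta$ each. The closed cells $u_1=0$ and $z_1=0$ map onto two facets each.
\end{example}

\begin{rmk}
The weight $\wt(b)=n\lambda-\sum_j\nu_j(b)\alpha_{i_j}$ is additive under multiplication. So the composite of $\mu$ with the affine projection $\nu\mapsto\lambda-\sum_j\nu_j\alpha_{i_j}$ is the usual algebraic moment map $x\mapsto\sum_ax_a\wt(a)$ of $T$. In particular, $\mu$ identifies every nonempty fiber of that map on $\Ptnn$ with a convex polytope.
\end{rmk}

\subsection{General case, via folding}\label{sec:fold}

We first record a statement about symmetries, still for simply-laced $G$. Take $F:=\sum_{a\in\BB_1}a$. Let $\Gamma$ be a subgroup of the finite group generated by $\eta$ and the diagram automorphisms fixing $\lambda$. It acts on $A$, permutes the basis, and fixes $F$. By (B3), it acts on $\KK$ by homogeneous PL maps. It preserves $\Ptnn$ (for $\eta$, see \cite[Theorem~8.7]{Lus94}), and by (C1) it permutes the cells. A superscript $\Gamma$ denotes fixed points.

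\begin{prop}\label{prop:sym}
The map $\mu$ is $\Gamma$-equivariant. There is a PL homeomorphism from the order complex of $Q^\Gamma$ to $\Delta^\Gamma$ which takes the order complex of $Q^\Gamma_{\le g}$ onto $\Delta_g^\Gamma$, for each $g\in Q^\Gamma$.
\end{prop}

\begin{proof}
An element $\gamma\in\Gamma$ carries the law of $\beta_n$ at $x$ to its law at $\gamma x$. So equivariance follows from Lemma~\ref{lem:lln}.

For $g\in Q^\Gamma$, replace $\delta$ by $\prod_\gamma\gamma\delta$, and replace $\Phi^t$ by the composite of the maps $\gamma\Phi^t\gamma^{-1}$. These maps commute with each other, by \eqref{eq:Phi} and density. The first assertion of Proposition~\ref{prop:cone} used only \eqref{eq:Phi} and the zero locus of $\delta$, so it holds for the new $\Phi$, which commutes with $\Gamma$. Hence $\Delta_g^\Gamma$ is a PL cone over $(\partial\Delta_g)^\Gamma$. A fixed point lies in $\Delta_h^\circ$ for a unique $h$, which must belong to $Q^\Gamma$. So $(\partial\Delta_g)^\Gamma$ is the union of the $\Delta_h^\Gamma$ over $h\in Q^\Gamma_{<g}$, and we conclude by induction.
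\end{proof}

In particular, the sets $(\Pi_g^{>0})^\Gamma$ for $g\in Q^\Gamma$ are nonempty and partition $(\Ptnn)^\Gamma$, and their closure poset is $Q^\Gamma$.

Now let $G$ be arbitrary. As in \cite[\S\S1.6, 8.8]{Lus94} and \cite{GKL19}, write $G=\dot G^\sigma$, where $\dot G$ is simply laced and $\sigma$ is a diagram automorphism whose orbits consist of pairwise nonadjacent nodes. We mark objects attached to $\dot G$ by a dot, and let $\dot J$ be the union of the orbits indexed by $J$. We have $W=\dot W^\sigma$. The Bruhat cells of $G/B^+$, and its totally nonnegative part, are the fixed loci of the corresponding $\sigma$-stable sets for $\dot G$. By (C1) and (C2), it follows that $\Ptnn=(\dot{\mathcal P}^{\dot J}_{\ge0})^\sigma$, and that the cells of $\Ptnn$ are the fixed loci of the $\sigma$-stable cells.

Choose a $\sigma$-invariant weight $\dot\lambda$. Choose the reduced word for $\dot G$ by replacing each letter of a reduced word for $G$ with its orbit. Applying $\sigma$ to this word only permutes commuting letters within each block. So $\sigma$ acts on $\dot\Delta$ by permuting coordinates, and $\Delta:=\dot\Delta^\sigma$ is a linear section of $\dot\Delta$.

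By Proposition~\ref{prop:sym}, $\dot\mu$ restricts to a homeomorphism $\mu:\Ptnn\to\Delta$. It takes each closed cell onto some $\dot\Delta_g\cap\Delta$, which is a union of faces of $\Delta$. Comparing closure posets gives $\dot Q^\sigma\cong Q$. Proposition~\ref{prop:sym} and (C3) for $G$ then show that this union is a PL ball, whose interior is the image of the cell. Theorem~\ref{main} is now proved in all types.

\begin{cor}\label{cor:ising}
The totally nonnegative orthogonal Grassmannian $\operatorname{OG}_{\ge0}(n,2n)$, and hence the compactified space of boundary correlations of planar Ising networks, is a regular CW complex.
\end{cor}

\begin{proof}
By \cite{GP}, the two spaces are homeomorphic, compatibly with their cells. The first is the subset of the totally nonnegative Grassmannian $\operatorname{Gr}_{\ge0}(n,2n)$ where complementary Pl\"ucker coordinates are equal. Its cells are its nonempty intersections with positroid cells, and their closure poset is the uncrossing poset of matchings.

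Take $G=\SL_{2n}$, and let $\lambda$ be the $n$th fundamental weight. The composite of $\eta$ with the nontrivial diagram automorphism (or with the identity, if $n=1$) exchanges complementary Pl\"ucker coordinates. By Proposition~\ref{prop:sym}, $\operatorname{OG}_{\ge0}(n,2n)$ is homeomorphic to the order complex of the uncrossing poset, with each closed cell corresponding to the cone over the order complex of the elements strictly below it. The latter complexes are spheres, by Hersh and Kenyon \cite{HK}.
\end{proof}

\end{document}
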